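\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathsf E}
\renewcommand{\P}{\mathsf P}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{The Integrability Threshold for Strong Well-Posedness of Fractional SDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study stochastic differential equations in $\R^d$ with additive fractional Brownian noise of Hurst parameter $H<1/2$ and drift in $L_q([0,T];L_p(\R^d))$, in the subcritical regime $\frac{Hd}p+\frac1q<1-H$. Let $p_*=2Hd/(1-2H+Hd)$. We prove strong existence and path-by-path uniqueness for $p>p_*$, and for $p=p_*$ when $p_*>1$. The threshold is sharp: for every $p<p_*$ path-by-path uniqueness can fail, and if $d\ge2$ there may be no strong solution. Subcriticality alone therefore does not imply strong well-posedness. We show that it does imply uniqueness in law in every dimension, and pathwise uniqueness in dimension one. The proofs use an entropy bound, the John--Str\"omberg inequality, a H\"older estimate for a path-dependent value function, and random drifts concentrated on small balls.
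\end{abstract}

\tableofcontents

\section{Introduction}

Fix $d\ge1$ and $T>0$, and let $B$ be a $d$-dimensional fractional Brownian motion with Hurst parameter $H$. We are interested in the equation
\begin{equation}\label{sde}
X_t=x+\int_0^tb(r,X_r)\,dr+B_t,\qquad t\in[0,T],
\end{equation}
where $b$ is a Borel vector field in $L_qL_p:=L_q([0,T];L_p(\R^d))$. The noise dominates the drift at small scales when
\begin{equation}\label{sub}
\kappa:=1-H-\frac{Hd}p-\frac1q>0 .
\end{equation}
The basic question is whether this subcriticality condition makes \eqref{sde} well posed.

For $H=1/2$ and $p\ge2$, strong well-posedness under \eqref{sub} is the theorem of Krylov and R\"ockner \cite{KR}. Davie \cite{Dav} showed for bounded drifts that uniqueness even holds for almost every fixed Brownian path. This path-by-path uniqueness was extended to the Krylov--R\"ockner class in \cite{ALL}.

For fractional noise the theory was developed by Nualart and Ouknine \cite{NO}, Catellier and Gubinelli \cite{CG}, Ba\~nos, Nilssen and Proske \cite{BNP}, and L\^e \cite{Le}. The results of Galeati and Gerencs\'er \cite{GG} give strong well-posedness if \eqref{sub} holds with $\min(q,2)$ in place of $q$. For $H<1/2$, Butkovsky, L\^e and Matsuda \cite{BLM} recently proved strong existence and path-by-path uniqueness under \eqref{sub} and the two further conditions
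\begin{equation}\label{old}
p\ge2Hd,\qquad \frac{Hd}p<\frac{p^{-1}-q^{-1}}{p^{-1}-2^{-1}}\Big(\frac12-H\Big)\ \text{ if }p\le\frac1{1-H}\text{ and }q>2,
\end{equation}
which serve to verify Novikov's criterion. Gu and Yu \cite{GY} obtain strong existence, without uniqueness, under \eqref{sub} for $2\le p,q<\infty$. They state the sufficiency of \eqref{sub} for strong well-posedness as an open problem.

Weak solutions exist under \eqref{sub}, and for $d=1$ so do strong solutions \cite{BLMy,BG}. Butkovsky and Mytnik \cite{BM} proved weak uniqueness for autonomous drifts of H\"older regularity greater than $\frac12-\frac1{2H}$, which for $L_p$ means $\frac{2Hd}p<1-H$. On the negative side, Hess-Childs and Rowan \cite{HR} used random shear flows to prove non-uniqueness and instability results for drifts of H\"older regularity less than $1-\frac1{2H}$.

We answer the question for $H<1/2$. For uniqueness in law the answer is yes. For strong well-posedness it is yes if $d=1$, and in general no if $d\ge2$. The missing condition is a lower bound on $p$, which we determine, and which replaces both conditions in \eqref{old}.

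Section~\ref{s:main} contains the statements, and Section~\ref{s:prelim} some general tools. Sections~\ref{s:key}--\ref{s:pbp} treat the range above the threshold. Weak uniqueness is proved in Section~\ref{s:weak}, and the counterexamples are built in Section~\ref{s:counter}. Section~\ref{s:proofs} assembles the proofs of the theorems.

\section{Main results}\label{s:main}

We use the solution concepts of \cite{BLM}. A \emph{solution along the path} $B(\omega)$ is a continuous function satisfying \eqref{sde} with an absolutely convergent integral. \emph{Path-by-path uniqueness} means that for almost every $\omega$ there is exactly one such solution for every $x\in\R^d$. A \emph{weak solution} is a pair $(X,B)$ on a filtered probability space such that $X$ is adapted and almost surely solves \eqref{sde}, and $B$ is an $(\F_t)$-fractional Brownian motion. The latter means that the Brownian motion $\widehat W$ in the canonical Volterra representation of $B$, which generates the same filtration as $B$, is an $(\F_t)$-Brownian motion. A solution is \emph{strong} if it is adapted to the augmented filtration of $B$. \emph{Pathwise uniqueness} means that two weak solutions on one filtered space, with the same $B$ and $x$, coincide.

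Throughout the article we assume
\begin{equation}\label{standing}
H\in(0,\tfrac12),\qquad p\in[1,\infty),\qquad q\in[1,\infty],\qquad\kappa>0.
\end{equation}
(For $p=\infty$ the conditions \eqref{old} are void, so that case is settled in \cite{BLM}.) Define
\[
p_*:=\frac{2Hd}{1-2H+Hd}.
\]

\begin{theorem}[Strong existence and path-by-path uniqueness]\label{t:strong}
Assume \eqref{standing} and
\begin{equation}\label{above}
p>p_*\qquad\text{or}\qquad p=p_*>1.
\end{equation}
Let $b\in L_qL_p$. Then path-by-path uniqueness holds for \eqref{sde}, and for each $x$ the solution $X^x$ is strong. Moreover, for every $m\ge1$,
\begin{equation}\label{lip}
\E\sup_{t\le T}|X^x_t-X^y_t|^m\le C|x-y|^m,\qquad x,y\in\R^d,
\end{equation}
where $C$ depends only on $m,H,d,p,q,T$ and $\|b\|_{L_qL_p}$.
\end{theorem}

\begin{theorem}[Sharpness]\label{t:sharp}
Assume \eqref{standing} and $p<p_*$. There is a drift $b\in L_\infty L_p\subset L_qL_p$ with the following property.
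\begin{enumerate}[(i)]
\item If $d\ge2$, then for $x=0$ pathwise uniqueness fails and \eqref{sde} has no strong solution.
\item If $d=1$, then with probability at least $1/2$ two different solutions along $B(\omega)$ start from a common point $x(\omega)$.
\end{enumerate}
In both cases path-by-path uniqueness fails.
\end{theorem}

\begin{theorem}[Weak uniqueness]\label{t:weak}
Assume \eqref{standing}, and let $b\in L_qL_p$ and $x\in\R^d$. Then \eqref{sde} has a weak solution, and the law of $(X,B)$ is unique. If $d=1$, pathwise uniqueness holds and the solution is strong.
\end{theorem}

The existence assertions in Theorem~\ref{t:weak} are due to \cite{BG}; our contribution is uniqueness.

\subsection{On parameters}

Suppose that $(p,H)\ne(1,\frac1{d+2})$. By Theorems~\ref{t:strong} and~\ref{t:sharp}, path-by-path uniqueness holds for all drifts in a subcritical class $L_qL_p$ \emph{if and only if} $p\ge p_*$. For $d\ge2$ the same is true of strong existence and of pathwise uniqueness. At the excluded pair, where $p=p_*=1$, we prove only Theorem~\ref{t:weak}. We do not treat the critical case $\kappa=0$.

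The inequality $p>p_*$ is equivalent to $H+\frac{Hd}p<\frac12+\frac{Hd}2$. It follows from the hypotheses of \cite{BLM}, and it is asked in \cite[Section~2.2]{BLM} whether it can replace the second condition in \eqref{old}. Theorem~\ref{t:strong} shows that it can replace both.

One always has $p_*<2$. Moreover $p_*<1$ if $H<\frac1{d+2}$, and \eqref{sub} implies $p>p_*$ if $H\ge\frac1d$. In these two ranges of $H$ subcriticality is sufficient. For $\frac1{d+2}<H<\frac1d$ there are subcritical exponents with $p<p_*$. For example, take $d=3$, $H=\frac14$, $q=\infty$. Then \eqref{sub} reads $p>1$ and \cite{BLM} requires $p\ge\frac32$, while strong well-posedness holds exactly for $p\ge\frac65$.

Here is a heuristic for $p_*$. Let $Hd<1$ and consider a bump of width $h^H$ and unit $L_p$ norm. The noise pays about $h^{Hd-1}$ visits of duration $h$ to it. Each visit changes the Jacobian of the flow by a relative amount $h^{1-H-Hd/p}$. The sum of the squares of these changes stays bounded as $h\to0$ precisely when $p\ge p_*$.

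\subsection{Strategies of proofs}

\textbf{Path-by-path uniqueness.} We bound all moments of the Jacobian for smooth drifts. Along the noise itself, the Jacobian is expanded into iterated integrals, as in \cite{Dav,BNP,GY}. We estimate them by alternating between two mixed-norm spaces, and this is where $p_*$ appears. To pass to the solution we use Pinsker's inequality, which needs only the expectation of the Cameron--Martin energy. This gives a bound in conditional probability for the logarithm of the Jacobian, and the John--Str\"omberg inequality \cite{Str} turns it into exponential moments. We conclude by Shaposhnikov's argument \cite{Sha}, in the form developed in \cite{ALL,BLM}.

\textbf{Weak uniqueness.} As in \cite{VZ}, the equation becomes Markovian when the prediction of the future noise is included in the state. We prove that the corresponding value function is H\"older continuous of every order below one, uniformly over smooth drifts of bounded norm. A telescoping argument then identifies the law of any weak solution.

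\textbf{Counterexamples.} For $d\ge2$ we use the mechanism of \cite{HR}: alternating random shears separate two particles scale by scale, by the Berry--Esseen theorem. The new point is to confine the shears to tiny balls. This makes the $L_p$ norm small, and the occupation time of the balls takes over the role of time. For $d=1$ the same fields make two solutions merge, and we reverse time.

\subsection{Notation}

Since \eqref{sub} is strict and $p_*$ does not involve $q$, we may and do assume $q<\infty$. Note that $q>1$. We write $\|f\|$ for the $L_qL_p$ norm, $f_r=f(r,\cdot)$, and $[\psi]_{s,t}$ for the total variation of $\psi$ on $[s,t]$. Conditioning on $\F_s$ is denoted by $\E^s$ and $\P^s$. A function of $(t,x)$ is \emph{regular} if it has compact support and is continuous together with all its spatial derivatives. Regular functions are dense in $L_qL_p$.

\textbf{Convention on constants.} Positive constants $c,C$ may change from line to line. They depend on $H,d,p,q,T$, on auxiliary exponents in the statement at hand and, when a drift $b$ is given, on an upper bound for $\|b\|$.

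\section{Preliminaries}\label{s:prelim}

\subsection{Representation of the noise}

Let $k(v)=c_Hv^{H-1/2}\I_{v>0}$ be the kernel of the Mandelbrot--Van Ness representation
\[
B_t=\int_\R\big(k(t-r)-k(-r)\big)\,dW_r .
\]
We may assume that this representation holds, that $(W_t)_{t\le0}$ is $\F_0$-measurable and that $(W_t)_{t\ge0}$ is an $(\F_t)$-Brownian motion. Indeed, extend the probability space by sampling $W$ from its conditional law given $B$. If $\xi$ is bounded and $\F_t$-measurable, then $\E[\xi|W]=\E[\xi|B]=\E[\xi|B_r,\,r\le t]$. Hence the increments of $W$ after time $t$ are independent of $\F_t\vee\sigma(W_r,\,r\le t)$, and we use this larger filtration.

A \emph{noise on $[s,T]$} is a process $Y_t=z_t+\int_s^tk(t-r)\,dW_r$ with a continuous $\F_s$-measurable path $z$. Thus $B$ is a noise on every $[s,T]$. We put $G_t=\int_0^tk(t-r)\,dW_r$. Abel's formula states that for bounded $f$,
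\begin{equation}\label{abel}
\int_s^tf(r)\,dr=\int_s^tk(t-v)e(v)\,dv,\qquad e(v)=c\int_s^v(v-r)^{-H-\frac12}f(r)\,dr .
\end{equation}
We shall also use scaling. Given $s$ and $h$, we have $B_{s+hr}=\E^sB_{s+hr}+h^H\widetilde G_r$, where $\widetilde G$ is a copy of $G$ independent of $\F_s$. For every path $z$, the function
\begin{equation}\label{scale}
\tilde f(r,y)=h^{1-H}f(s+hr,z_r+h^Hy),\quad r\in[0,1],\qquad\text{satisfies}\quad\|\tilde f\|\le h^\kappa\|f\|.
\end{equation}

\subsection{A Krylov estimate}

The first lemma allows us to treat Borel functions pointwise.

\begin{lemma}\label{l:major}
Let $g\colon[0,T]\times\R^d\to[0,\infty]$ be Borel with $\|g\|<\infty$, and let $\eps>0$. There are $0\le g_1\le g_2\le\dots$ in $C_c$ such that $g\le\sup_lg_l$ everywhere and $\|g_l\|\le\|g\|+\eps$.
\end{lemma}

\begin{proof}
Write $g=\sum_{i\ge1}c_i\I_{A_i}$ with $c_i>0$ and bounded Borel sets $A_i$. Since $p,q<\infty$, there are open sets $O_i\supset A_i$ with $c_i\|\I_{O_i\setminus A_i}\|\le2^{-i}\eps$. The function $\sum_ic_i\I_{O_i}$ is lower semicontinuous, so it is an increasing limit of nonnegative functions in $C_c$.
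\end{proof}

Let $P_v$ be the convolution with the law of $G_v$, a Gaussian law with covariance $cv^{2H}\mathrm{Id}$. For $j=0,1$ we have $\|\nabla^jP_vg\|_{L_\infty}\le Cv^{-jH-Hd/p}\|g\|_{L_p}$, and so
\begin{equation}\label{heat}
\int_u^t\|\nabla^jP_{r-u}f_r\|_{L_\infty}\,dr\le C\|f\|(t-u)^{\kappa+(1-j)H}.
\end{equation}
Let $Y$ be a noise on $[s,T]$. The martingale $u\mapsto\E^uY_r$ has differential $k(r-u)\,dW_u$. If $f$ is regular and $\phi$ is continuous, adapted and of finite variation, It\^o's formula gives
\begin{multline}\label{ito}
f_r(Y_r+\phi_r)=P_{r-s}f_r(\E^sY_r+\phi_s)\\
+\int_s^r\nabla P_{r-u}f_r(\E^uY_r+\phi_u)\big(d\phi_u+k(r-u)\,dW_u\big).
\end{multline}
Estimates of the following kind were obtained by stochastic sewing in \cite{BLMy,BG}. We need only first moments.

\begin{lemma}\label{l:krylov}
Let $Y$ be a noise on $[s,T]$ and $t\in[s,T]$.
\begin{enumerate}[(i)]
\item If $\phi$ is adapted and c\`adl\`ag with $\E[\phi]_{s,t}<\infty$, and $f\ge0$ is Borel, then
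\[
\E\int_s^tf_r(Y_r+\phi_r)\,dr\le C\|f\|(t-s)^\kappa\big((t-s)^H+\E[\phi]_{s,t}\big).
\]
\item If $\psi$ is adapted and $\psi=\int_s^\cdot b_r(Y_r+\psi_r)\,dr$, the integral converging absolutely, then $\E[\psi]_{s,t}\le C(t-s)^{H+\kappa}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $f$ be regular. A jump of $\phi$ at time $u$ adds to \eqref{ito} a term bounded by $\|\nabla P_{r-u}f_r\|_{L_\infty}|\phi_u-\phi_{u-}|$. Take expectations, integrate in $r$ and use \eqref{heat}. The resulting bound extends to $C_c$ by approximation, and to Borel functions by Lemma~\ref{l:major}.

(ii) Let $\phi$ be $\psi$ stopped when its variation reaches $l$. Then $[\phi]_{s,t}\le\int_s^t|b_r|(Y_r+\phi_r)\,dr$. If $C\|b\|(t-s)^\kappa\le\frac12$, part (i) yields $\E[\phi]_{s,t}\le C(t-s)^{H+\kappa}$, and we let $l\to\infty$. A longer interval is split into boundedly many short ones.
\end{proof}

\subsection{Oscillation in probability}

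The next lemma is a version of the John--Str\"omberg inequality \cite{Str} for processes.

\begin{lemma}\label{l:JS}
Let $\Lambda$ be a continuous adapted real process on $[s,t]$. Suppose that $\P^u(|\Lambda_t-\Lambda_u|>1)\le\eps$ almost surely for every $u\in[s,t]$. Then
\[
\P^s\Big(\sup_{u\in[s,t]}|\Lambda_u-\Lambda_s|\ge3j\Big)\le(2\eps)^j,\qquad j\in\N.
\]
\end{lemma}

\begin{proof}
The hypothesis extends to stopping times with finitely many values, and then to all stopping times in $[s,t]$ by approximation from above and Fatou's lemma. Let $\tau_0=s$, and let $\tau_{j+1}$ be the first $u\in[\tau_j,t]$ with $|\Lambda_u-\Lambda_{\tau_j}|=3$, or $\infty$ if there is none. If $\tau_{j+1}\le t$, then $\Lambda_t$ differs by more than $1$ from $\Lambda_{\tau_j}$ or from $\Lambda_{\tau_{j+1}}$. Hence $\P^s(\tau_{j+1}\le t)\le2\eps\,\P^s(\tau_j\le t)$. The event in the statement is contained in $\{\tau_j\le t\}$.
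\end{proof}

\section{Key bounds on iterated integrals}\label{s:key}

In this section the time interval is $[0,1]$, and constants depend only on $H,d,p,q$. Let $\mathsf p_v$ be the centred Gaussian density on $\R^d$ with covariance $4v^{2H}\mathrm{Id}$. The symbols $D_i$ stand for operators from the set $\{\mathrm{Id},\partial_1,\dots,\partial_d\}$.

\subsection{Gaussian densities}

For fractional Brownian motion, the following derivative bound and its proof by Cauchy's formula are due to Gu and Yu \cite[Section~2.3]{GY}. We need it for $G$.

\begin{lemma}\label{l:density}
Let $0=s_0<s_1<\dots<s_n\le1$ and $\Delta_i=s_i-s_{i-1}$. Put $\ell_i=\min(\Delta_i,\Delta_{i+1})$ for $i<n$ and $\ell_n=\Delta_n$. The density $\pi$ of $(G_{s_1},\dots,G_{s_n})$ satisfies
\[
|D_1\cdots D_n\pi(x)|\le C^n\prod_{i:D_i\ne\mathrm{Id}}\ell_i^{-H}\ \prod_{i=1}^n\mathsf p_{\Delta_i}(x_i-x_{i-1}),
\]
where $D_i$ acts on $x_i$ and $x_0=0$.
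\end{lemma}

\begin{proof}
Let $\Sigma$ be the covariance matrix of $(G^1_{s_i})_{i\le n}$, and let $|x|_*^2=\langle x,(\Sigma^{-1}\otimes\mathrm{Id})x\rangle$. We claim that
\begin{equation}\label{three}
\det\Sigma\ge c^n\prod_i\Delta_i^{2H},\qquad
\frac12\sum_i\frac{|x_i-x_{i-1}|^2}{\Delta_i^{2H}}\le|x|_*^2\le C\sum_i\frac{|x_i|^2}{\ell_i^{2H}}.
\end{equation}
The first bound holds because $G^1_{s_i}$ has conditional variance $c\Delta_i^{2H}$ given $\F_{s_{i-1}}$.

For the second, consider the covariance matrix of the increments $B^1_{s_i}-B^1_{s_{i-1}}$. Its off-diagonal entries are nonpositive since $H<\frac12$. Its row sums are nonnegative since $t\mapsto\E B^1_tB^1_{s_n}$ increases on $[0,s_n]$. It is thus diagonally dominant, and at most $2\operatorname{diag}(\Delta_i^{2H})$ as a quadratic form. The same upper bound holds for the increments of $G^1$, because $B-G$ is independent of $G$.

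For the third, take $\varphi_0\in C_c^\infty(-\frac12,\frac12)$ with $\varphi_0(0)=1$. Given $a\in\R^n$, put
\[
\varphi(t)=\sum_ia_i\ell_i^{2H}\varphi_0\Big(\frac{t-s_i}{\ell_i}\Big),\qquad S=\sum_ia_i^2\ell_i^{2H}.
\]
The summands of $\varphi$ have disjoint supports in $(0,\infty)$. By \eqref{abel}, $\varphi=k*e$ with $e$ supported in $(0,\infty)$ and $|\hat e(\xi)|=c|\xi|^{H+1/2}|\hat\varphi(\xi)|$. At most two summands contribute to any increment of $\varphi$, so by scaling
\[
\|e\|_{L_2}^2=c\iint\frac{|\varphi(t)-\varphi(u)|^2}{|t-u|^{2+2H}}\,dt\,du\le CS.
\]
Now $S=\sum_ia_i\varphi(s_i)=\E\big[\sum_ia_iG^1_{s_i}\int e\,dW^1\big]\le\langle a,\Sigma a\rangle^{1/2}(CS)^{1/2}$. Hence $\Sigma\ge c\operatorname{diag}(\ell_i^{2H})$, and \eqref{three} is proved.

The function $\pi$ is entire. For $w\in(\mathbb C^d)^n$ with $|w_i|\le\ell_i^H$, \eqref{three} gives
\begin{align*}
|\pi(x+w)|&\le(\det\Sigma)^{-d/2}\exp\big(-\tfrac12|x+\operatorname{Re}w|_*^2+\tfrac12|\operatorname{Im}w|_*^2\big)\\
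&\le C^n(\det\Sigma)^{-d/2}e^{-|x|_*^2/4}\le C^n\prod_i\mathsf p_{\Delta_i}(x_i-x_{i-1}).
\end{align*}
Apply Cauchy's formula on a circle of radius $\ell_i^H$ in each differentiated variable.
\end{proof}

\subsection{Mixed-norm estimates}

For $a\in\{0,1,2\}$ define
\[
K_af(s,x)=\int_s^1(t-s)^{-aH}(\mathsf p_{t-s}*f_t)(x)\,dt .
\]
Let $E_0$ be the space of bounded Borel functions with the supremum norm.

\begin{lemma}\label{l:K}
Assume \eqref{above}. There is a mixed-norm space $E_1=L_{\bar q}L_{\bar p}$ such that
\[
\|K_{1+i-j}(f\phi)\|_{E_i}\le C\|f\|\,\|\phi\|_{E_j},\qquad i,j\in\{0,1\}.
\]
\end{lemma}

\begin{proof}
By Young's inequality in space and then in time, $K_a$ maps $L_{q_1}L_{p_1}$ to $L_{q_2}L_{p_2}$ if $1\le p_1\le p_2$, $1\le q_1\le q_2$ and
\begin{equation}\label{young}
aH+Hd\Big(\frac1{p_1}-\frac1{p_2}\Big)+\frac1{q_1}-\frac1{q_2}<1.
\end{equation}
For $p_2=q_2=\infty$ the bound holds at every point. For $\theta\in[0,1]$ put
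\[
\frac1{\bar p}=\theta\min\Big(\frac1p,1-\frac1p\Big),\qquad\frac1{\bar q}=\frac\theta q,\qquad e_\theta=\frac{Hd}{\bar p}+\frac1{\bar q}.
\]
We take $\frac1{p_1}=\frac1p+\frac j{\bar p}$ and $\frac1{p_2}=\frac i{\bar p}$, and likewise for $q_1,q_2$. These exponents are admissible if $e_\theta<H+\kappa$, since then $\frac1q+\frac1{\bar q}<1$. The left side of \eqref{young} equals $1-\kappa+(i-j)(H-e_\theta)$. It therefore suffices to have $|e_\theta-H|<\kappa$. Now $e_0=0$ and
\[
e_1-(H-\kappa)=1-2H-Hd\Big(\frac2p-1\Big)^+.
\]
This is positive if $p>p_*$, and then a suitable $\theta$ exists by continuity.

Let $p=p_*\in(1,2)$ and take $\theta=1$. Then $\bar p=p'$, $\bar q=q$ and $e_1=H-\kappa$. Only the case $(i,j)=(1,0)$ is left, that is, the boundedness of $K_2\colon L_qL_p\to L_qL_{p'}$. Put $\alpha=\frac{1-2H}H=d(\frac1p-\frac1{p'})\in(0,d)$. We have
\[
v^{-2H}\mathsf p_v(y)\le C(v+|y|^{1/H})^{-2H-Hd}.
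\]
The right side decreases in $v$, and its integral over $v>0$ is $C|y|^{\alpha-d}$. Therefore
\[
|K_2f(s,x)|\le C\int_{\R^d}|y|^{\alpha-d}Mf(s,x-y)\,dy,
\]
where $M$ is the Hardy--Littlewood maximal operator in time. Convolution with $|y|^{\alpha-d}$ maps $L_p$ to $L_{p'}$ by the Hardy--Littlewood--Sobolev inequality. The operator $M$ is bounded on $L_q(\R;L_p)$ for $1<p,q<\infty$ by the Fefferman--Stein inequality \cite{FS}.
\end{proof}

\begin{proposition}\label{p:iter}
Assume \eqref{above}. For regular scalar functions $f^1,\dots,f^n$,
\begin{equation}\label{iter}
\Big|\E\int_{0<s_1<\dots<s_n<1}\prod_{i=1}^n(D_if^i)(s_i,G_{s_i})\,ds\Big|\le C^n\prod_{i=1}^n\|f^i\|.
\end{equation}
Moreover, for Borel $f\ge0$,
\begin{equation}\label{energy}
\E\int_{0<r<t<1}(t-r)^{-2H}f(r,G_r)f(t,G_t)\,dr\,dt\le C\|f\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Integrate by parts and apply Lemma~\ref{l:density}. Each $\ell_i\le1$ equals $\Delta_i$ or $\Delta_{i+1}$, so
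\[
\prod_{i:D_i\ne\mathrm{Id}}\ell_i^{-H}\le\sum_\omega\prod_{i=1}^n\Delta_i^{-a_iH},\qquad a_i=1+\omega_{i-1}-\omega_i,
\]
where the sum is over $\omega_1,\dots,\omega_{n-1}\in\{0,1\}$, and $\omega_0=\omega_n=0$. The left side of \eqref{iter} is thus at most
\[
C^n\sum_\omega K_{a_1}\Big(|f^1|\,K_{a_2}\big(|f^2|\cdots K_{a_n}|f^n|\big)\Big)(0,0).
\]
By Lemma~\ref{l:K}, the map $\phi\mapsto K_{a_i}(|f^i|\phi)$ sends $E_{\omega_i}$ to $E_{\omega_{i-1}}$ with norm at most $C\|f^i\|$. This proves \eqref{iter}. Similarly, the left side of \eqref{energy} is at most $CK_0(fK_2f)(0,0)\le C\|f\|^2$.
\end{proof}

\section{Stability in moment norms}\label{s:stab}

For a regular drift, let $\Phi_{s,t}(x)$ be the value at time $t$ of the solution started from $x$ at time $s$.

\begin{proposition}\label{p:jac}
Assume \eqref{above}, and let $b$ be regular. For every $m\ge1$,
\[
\sup_{s,x}\E\sup_{t\in[s,T]}|\nabla\Phi_{s,t}(x)|^m\le C .
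\]
\end{proposition}

\begin{proof}
\textbf{Step 1: the unit interval.} Let $f$ be a regular vector field on $[0,1]\times\R^d$, and let $X=\int_0^\cdot f_r(X_r)\,dr+G$. For a path $y$, let $J(y)$ be the value at time $1$ of the solution of $\dot J=\nabla f_t(y_t)J$, $J_0=\mathrm{Id}$. We claim that, with $C=C(H,d,p,q)$,
\begin{equation}\label{unit}
\P\big(|J(X)-\mathrm{Id}|>\tfrac12\big)\le C\|f\|.
\end{equation}
We may suppose that $\|f\|$ is small. The matrix $J\otimes J$ solves the linear equation with coefficient $\nabla f\otimes\mathrm{Id}+\mathrm{Id}\otimes\nabla f$. Expand $J(G)$ and $J(G)\otimes J(G)$ in Picard series. By \eqref{iter}, the expectation of the $n$th term of either series has norm at most $(C\|f\|)^n$. Both expectations are therefore within $C\|f\|$ of the identity. Expanding $(J-\mathrm{Id})\otimes(J-\mathrm{Id})$, we get
\begin{equation}\label{JG}
\E|J(G)-\mathrm{Id}|^2\le C\|f\|.
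\end{equation}

Let $e$ be given by \eqref{abel} for the function $r\mapsto f_r(G_r)$. It is bounded and adapted. By Girsanov's theorem, the law of $X$ is the law of $G$ under
\[
d\mathsf Q=\exp\Big(\int_0^1e\,dW-\frac12\int_0^1|e|^2\,dv\Big)d\P .
\]
For $r<t$ we have $\int_t^\infty(v-r)^{-H-1/2}(v-t)^{-H-1/2}\,dv=C(t-r)^{-2H}$. Hence \eqref{energy} bounds the relative entropy of $\P$ with respect to $\mathsf Q$:
\[
\E\log\frac{d\P}{d\mathsf Q}=\frac12\E\int_0^1|e|^2\,dv\le C\|f\|^2 .
\]
By Pinsker's inequality, the laws of $X$ and $G$ are within $C\|f\|$ in total variation. Together with \eqref{JG} this gives \eqref{unit}.

\textbf{Step 2: all moments.} Fix $s,x$ and a unit vector $a$. Put $J_t=\nabla\Phi_{s,t}(x)$ and $\Lambda_t=\log|J_ta|$. For $s\le u<t$, condition on $\F_u$ and rescale $[u,t]$ as in \eqref{scale}. This transforms $J_tJ_u^{-1}$ into the matrix $J(X)$ of Step~1, with $\|f\|\le(t-u)^\kappa\|b\|$. Since $\log2<1$,
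\[
\P^u(|\Lambda_t-\Lambda_u|>1)\le\P^u\big(|J_tJ_u^{-1}-\mathrm{Id}|>\tfrac12\big)\le C(t-u)^\kappa .
\]
Choose $h$ with $2Ch^\kappa\le e^{-4m}$. By Lemma~\ref{l:JS},
\[
\E^u\exp\Big(m\sup_{r\in[u,t]}|\Lambda_r-\Lambda_u|\Big)\le C\qquad\text{whenever }t-u\le h.
\]
Successive conditioning over at most $T/h+1$ intervals gives $\E\sup_t|J_ta|^m\le C$.
\end{proof}

\section{Strong existence and path-by-path uniqueness}\label{s:pbp}

In this section we assume \eqref{above}, and we put $\gamma=\kappa/2$, $\eta=\gamma/20$ and $\beta=1-2\eta$.

\subsection{Pathwise estimates}

For $f\in C_c$ let $U^f_{s,t}(x)=\int_s^tf_r(B_r+x)\,dr$ and
\[
\Xi(f)=\sup_{s<t}\,(t-s)^{-\gamma}\big\|(1+|\cdot|^2)^{-\eta/2}U^f_{s,t}\big\|_{C^\beta(\R^d)}.
\]

\begin{lemma}\label{l:Xi}
For $f\in C_c$ we have $\E\,\Xi(f)\le C\|f\|$. For every continuous path $\psi$ of finite variation on $[s,t]$,
\begin{equation}\label{sew}
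\Big|\int_s^tf_r(B_r+\psi_r)\,dr-U^f_{s,t}(\psi_s)\Big|\le C\,\Xi(f)(1+\sup|\psi|)^\eta[\psi]_{s,t}^\beta(t-s)^\gamma .
\end{equation}
\end{lemma}

\begin{proof}
By Fatou's lemma it is enough to prove the first claim for regular $f$. Let $m$ be even. The $m$th power of an integral is $m!$ times an integral over a simplex, so \eqref{scale} and \eqref{iter} give
\[
\E|U^f_{s,t}(x)|^m+\E|\nabla U^f_{s,t}(x)|^m\le C\|f\|^m(t-s)^{m\kappa}.
\]
If $m\eta>d$, the same bound holds for the $m$th moment of the $W^1_m(\R^d)$ norm of $(1+|\cdot|^2)^{-\eta/2}U^f_{s,t}$. For large $m$, Morrey's embedding and Kolmogorov's criterion yield $\E\,\Xi(f)\le C\|f\|$.

The germ $A_{s,t}=U^f_{s,t}(\psi_s)$ has defect $A_{s,t}-A_{s,u}-A_{u,t}=U^f_{u,t}(\psi_s)-U^f_{u,t}(\psi_u)$, which is bounded by the right side of \eqref{sew}. Its Riemann sums converge to the integral, as $f$ is continuous. Since $\beta+\gamma>1$, \eqref{sew} follows from the deterministic sewing lemma.
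\end{proof}

Let $b\in L_qL_p$. Choose regular $b^n$ with $\|b^n-b\|\le4^{-n}$, and let $\Phi^n$ be their flows. The function $g=|b|+\sum_{n\ge1}2^n|b-b^n|$ has finite norm, and everywhere
\[
|b|\le g,\qquad|b^n|\le g,\qquad|b-b^n|\le2^{-n}g .
\]
For $R\in\N$, let $A_{n,R}$ be the least constant such that
\[
|\Phi^n_{iT/N,jT/N}(x)-\Phi^n_{iT/N,jT/N}(y)|\le A_{n,R}N^\eta|x-y|^\beta
\]
for all $|x|,|y|\le R$, all powers of two $N$ and all $0\le i\le j\le N$.

\begin{lemma}\label{l:event}
On an event $\Omega^*$ of full probability, determined by $B$, the following hold.
\begin{enumerate}[(a)]
\item $\sup_n\big(\Xi(b^n)+\Xi(|b^n|)\big)<\infty$.
\item $\liminf_nA_{n,R}<\infty$ for every $R$.
\item There is $\Theta<\infty$ such that for all $s<t$ and all continuous $\psi$ of finite variation,
\[
\int_s^tg_r(B_r+\psi_r)\,dr\le\Theta(1+\sup|\psi|)^\eta(1+[\psi]_{s,t}^\beta)(t-s)^\gamma .
\]
\item For every $R$ there is $L_R<\infty$ such that every solution $y$ on an interval $[s,T]$, with drift $b$ or $b^n$ and $|y_s|\le R$, satisfies $\int_u^tg_r(y_r)\,dr\le L_R(t-u)^\gamma$ for $s\le u\le t\le T$.
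\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{l:Xi}, because $\Xi$ is subadditive and $\sum_n\|b^{n+1}-b^n\|<\infty$. For large $m$, Morrey's embedding and Proposition~\ref{p:jac} give $\E A_{n,R}^m\le C_R\sum_NN^{2-m\eta}<\infty$, uniformly in $n$. Thus (b) follows from Fatou's lemma. For (c), apply \eqref{sew} to the functions $g_l$ of Lemma~\ref{l:major} and take $\Theta=C\liminf_l\Xi(g_l)$, which has finite expectation.

In (d), the path $\psi=y-B$ has finite variation $v=[\psi]_{s,T}\le\int_s^Tg_r(y_r)\,dr$. By (c),
\[
v\le\Theta T^\gamma(1+R+\sup|B|+v)^\eta(1+v^\beta).
\]
As $\eta+\beta<1$, this bounds $v$. A second application of (c) gives the claim.
\end{proof}

\subsection{Convergence of the smooth flows}

\begin{proposition}\label{p:pbp}
On $\Omega^*$, equation \eqref{sde} has exactly one solution for every $x$, and this solution is the uniform limit of $\Phi^n_{0,\cdot}(x)$.
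\end{proposition}

\begin{proof}
Fix $\omega\in\Omega^*$ and $x$. The letter $L$ denotes constants that may depend on both.

\textbf{Step 1: existence.} By Lemma~\ref{l:event}(d), the paths $y^n=\Phi^n_{0,\cdot}(x)$ are equicontinuous and $[y^n-B]_{0,T}\le L$. Let $y$ be the limit of a subsequence. Then $y-B$ has finite variation, so $\int_0^Tg_r(y_r)\,dr<\infty$ by (c). For $l\le n$ it follows that
\[
\int_0^T|b^n_r(y^n_r)-b_r(y_r)|\,dr\le L2^{-l}+\int_0^T|b^l_r(y^n_r)-b^l_r(y_r)|\,dr .
\]
Let $n\to\infty$ along the subsequence, and then $l\to\infty$. This shows that $y$ is a solution.

\textbf{Step 2: uniqueness.} Let $y$ be any solution starting from $x$. Let $N$ be a power of two, $h=T/N$, $t_i=ih$ and $z^i=\Phi^n_{t_i,\cdot}(y_{t_i})$. By (d), all these paths stay in a ball whose radius $R$ depends only on $\omega$ and $x$. Put
\[
a_i=\int_{t_i}^{t_{i+1}}g_r(y_r)\,dr,\qquad\tilde a_i=\int_{t_i}^{t_{i+1}}|b^n_r(z^i_r)|\,dr,\qquad\text{so that }\sum_ia_i\le L .
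\]
Apply \eqref{sew} with $f=|b^n|$ to $y-B$ and to $z^i-B$, which agree at $t_i$. By (a) we obtain $\tilde a_i\le a_i+L(a_i^\beta+\tilde a_i^\beta)h^\gamma$. Since $\gamma/(1-\beta)\ge1$, Young's inequality gives $\tilde a_i\le L(a_i+h)$. The same comparison with $f=b^n$ then yields
\[
|y_{t_{i+1}}-z^i_{t_{i+1}}|\le2^{-n}a_i+L(a_i+h)^\beta h^\gamma .
\]
By the flow property,
\[
y_{t_j}-\Phi^n_{0,t_j}(x)=\sum_{i<j}\big(\Phi^n_{t_{i+1},t_j}(y_{t_{i+1}})-\Phi^n_{t_{i+1},t_j}(z^i_{t_{i+1}})\big).
\]
By (b), $A_{n,R}$ is bounded along a subsequence that depends neither on $y$ nor on $N$. Along it,
\[
\limsup_n|y_{t_j}-\Phi^n_{0,t_j}(x)|\le LN^\eta\sum_i(a_i+h)^{\beta^2}h^{\beta\gamma}\le LN^{\eta+1-\beta^2-\beta\gamma}\le LN^{-5\eta}.
\]
Letting $N\to\infty$ shows that all solutions agree at dyadic times, and hence everywhere. By Step~1, the whole sequence $(y^n)$ converges to the unique solution.
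\end{proof}

\section{Weak uniqueness}\label{s:weak}

In this section we assume only \eqref{standing}.

\subsection{Regularity of the value function}

Let $b$ be regular, and let $F\colon C([0,T];\R^d)\to[-1,1]$ be $1$-Lipschitz. For $s\in[0,T]$ and a continuous path $z$, let $X=X^{s,z}$ be equal to $z$ on $[0,s]$ and solve
\[
X_r=z_r+\psi_r+\int_s^rk(r-v)\,dW_v,\qquad\psi_r=\int_s^rb_v(X_v)\,dv,\qquad r\in[s,T].
\]
Put $\psi=0$ on $[0,s]$ and $V(s,z)=\E F(X^{s,z})$. The \emph{state} at time $t\ge s$ is the $\F_t$-measurable path
\[
Z_t(r)=z_r+\psi_{r\wedge t}+\int_s^tk(r-v)\,dW_v,\qquad r\in[0,T].
\]
Since $X^{s,z}=X^{t,Z_t}$, we have the Markov property
\begin{equation}\label{markov}
\E^tF(X^{s,z})=V(t,Z_t).
\end{equation}
For a continuous path $\xi$ that is $C^1$ on $(s,T]$, define
\[
|\xi|_s=\sup_{r\in[0,T]}|\xi_r|+\sup_{r\in(s,T]}(r-s)|\xi'_r| .
\]

\begin{proposition}\label{p:holder}
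For every $\alpha\in(0,1)$ we have $|V(s,z+\xi)-V(s,z)|\le C|\xi|_s^\alpha$ for all $s,z,\xi$. The constant depends on $b$ only through $\|b\|$.
\end{proposition}

\begin{proof}
Let $A$ be the best constant in this inequality. It is finite by Gr\"onwall's lemma, since $b$ is regular and $|F|\le1$.

\textbf{Step 1: size of the state.} We claim that
\begin{equation}\label{state}
\E|Z_t-z|_t\le C(t-s)^H .
\end{equation}
The term $\psi_{\cdot\wedge t}$ is covered by Lemma~\ref{l:krylov}(ii). For the Gaussian term $\zeta$, scale to $s=0$, $t=1$ and $r\in[0,\infty)$. On $[0,1]$ we have $\zeta=G$. For $r>1$, integration by parts gives
\[
\zeta_r=k(r)W_1+\int_0^1k'(r-v)(W_v-W_1)\,dv .
\]
Hence $|\zeta_r|+(r-1)|\zeta'_r|\le C|W_1|+C\int_0^1(1-v)^{H-3/2}|W_v-W_1|\,dv$. The right side has finite expectation, which proves \eqref{state}.

Now let $\delta=|\xi|_s>0$ and $h=(M\delta)^{1/H}$, with $M\ge1$ to be chosen. Fix a smooth function $\chi\colon\R\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Split $\xi=\xi^0+\xi^1$, where $\xi^1_r=\chi((r-s)/h)\xi_r$.

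\textbf{Step 2: the shift $\xi^0$.} Let $t=(s+2h)\wedge T$. The states at time $t$ of $X^{s,z+\xi^0}$ and $X^{s,z}$ differ by $\xi^0+(\tilde\psi-\psi)_{\cdot\wedge t}$, where $\tilde\psi$ and $\psi$ are the two drift terms. Since $\xi^0$ vanishes on $(t,T]$, adding it to the state just adds it to the solution, which changes $F$ by at most $\delta$. By \eqref{markov} and Lemma~\ref{l:krylov}(ii),
\begin{equation}\label{shift0}
|V(s,z+\xi^0)-V(s,z)|\le\delta+A\,\E\big([\psi]_{s,t}+[\tilde\psi]_{s,t}\big)^\alpha\le\delta+CA\,M^\alpha h^{\kappa\alpha}\delta^\alpha .
\end{equation}

\textbf{Step 3: the shift $\xi^1$.} We have $|\xi^1|_s\le C\delta$. Apply \eqref{abel} to $(\xi^1)'$ to write $\xi^1_r=\int_s^rk(r-v)e(v)\,dv$. Split the integral defining $e(v)$ at $(s+v)/2$ and integrate by parts on the first half. This gives
\[
|e(v)|\le C\delta(v-s)^{-H-1/2}\I_{v>s+h}.
\]
Let $t_j=(s+2^jh)\wedge T$ and $I_j=\int_{t_{j-1}}^{t_j}e\,dW$ for $j\ge1$. The variable $I_j$ is centred Gaussian, with standard deviation at most $C\delta(2^jh)^{-H}$. Put $z^\theta=z+\xi^0+\theta\xi^1$, and let $Z^\theta$ be the corresponding state. The Cameron--Martin theorem and \eqref{markov} give
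\[
\frac d{d\theta}V(s,z^\theta)=\sum_j\E\big[F(X^{s,z^\theta})I_j\big]=\sum_j\E\big[\big(V(t_j,Z^\theta_{t_j})-V(t_j,z^\theta)\big)I_j\big].
\]
By H\"older's inequality and \eqref{state},
\begin{equation}\label{shift1}
|V(s,z+\xi)-V(s,z+\xi^0)|\le CA\delta\sum_{j\ge1}(2^jh)^{-H(1-\alpha)}\le CA\,M^{\alpha-1}\delta^\alpha .
\end{equation}

\textbf{Step 4: conclusion.} Choose $M$ so that $CM^{\alpha-1}\le\frac14$ in \eqref{shift1}. Then choose $\delta_0\le1$ so that $CM^\alpha h^{\kappa\alpha}\le\frac14$ in \eqref{shift0} whenever $\delta\le\delta_0$. For $\delta>\delta_0$ use $|V|\le1$. We obtain $A\le\max(1+A/2,\,2\delta_0^{-\alpha})$, and so $A\le2\delta_0^{-\alpha}$.
\end{proof}

\subsection{Local errors}

Let $h=T/N$ and $t_i=ih$.

\begin{lemma}\label{l:local}
Let $f$ be regular. Let $\phi^1,\phi^2$ be adapted c\`adl\`ag processes that are continuous on each $[t_i,t_{i+1})$, agree at each $t_i$, and satisfy $\E[\phi^j]_{0,T}\le L$. Then
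\[
\sum_i\E\Big|\int_{t_i}^{t_{i+1}}\big(f_r(B_r+\phi^1_r)-f_r(B_r+\phi^2_r)\big)\,dr\Big|\le C\|f\|(1+L)h^{\kappa/2}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{ito} with $s=t_i$ to both processes, subtract, and integrate in $r$. The initial terms cancel. By \eqref{heat}, the $d\phi^j$ terms contribute at most $C\|f\|Lh^\kappa$ in total. There remain the integrals $\int_{t_i}^{t_{i+1}}\Gamma_u\,dW_u$, where
\[
\Gamma_u=\int_u^{t_{i+1}}k(r-u)\big(\nabla P_{r-u}f_r(\E^uB_r+\phi^1_u)-\nabla P_{r-u}f_r(\E^uB_r+\phi^2_u)\big)\,dr .
\]
The first two derivatives of the standard Gaussian density, shifted by a bounded amount, are dominated by a multiple of the Gaussian density with twice the variance. Treating $|x-y|\le v^H$ and $|x-y|>v^H$ separately, we get
\[
|\nabla P_vf_r(x)-\nabla P_vf_r(y)|\le C|x-y|^{1/2}v^{-3H/2}\big(P_vP_v|f_r|(x)+P_vP_v|f_r|(y)\big).
\]
Thus $|\Gamma_u|\le C|\phi^1_u-\phi^2_u|^{1/2}(Q^1_u+Q^2_u)$, where $a=(1+H)/2$ and
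\[
Q^j_u=\int_u^{t_{i+1}}(r-u)^{-a}g^j_{u,r}\,dr,\qquad g^j_{u,r}=\E^u\big[(P_{r-u}|f_r|)(B_r+\phi^j_u)\big].
\]
We have $g^j_{u,r}\le C(r-u)^{-Hd/p}\|f_r\|_{L_p}$ and $a\ge H+\kappa/2$. H\"older's inequality gives
\begin{align*}
\int_r^{t_{i+1}}(r'-u)^{-a}g^j_{u,r'}\,dr'&\le(r-u)^{-a+H+\kappa/2}\int_u^{t_{i+1}}(r'-u)^{-H-\kappa/2}g^j_{u,r'}\,dr'\\
&\le C\|f\|h^{\kappa/2}(r-u)^{-a+H+\kappa/2}.
\end{align*}
Writing $(Q^j_u)^2$ as twice an integral over $r<r'$, we conclude that
\[
(Q^j_u)^2\le C\|f\|h^{\kappa/2}\int_u^{t_{i+1}}(r-u)^{\kappa/2-1}g^j_{u,r}\,dr .
\]
For fixed $v=r-u$, apply Lemma~\ref{l:krylov}(i) to the function $P_v|f|$ and the process $r\mapsto\phi^j_{(r-v)^+}$. This gives $\E\int_v^Tg^j_{r-v,r}\,dr\le C\|f\|(1+L)$. Integrating over $v\in(0,h)$, we find
\[
\E\int_0^T(Q^j_u)^2\,du\le C\|f\|^2(1+L)h^\kappa .
\]
Let $S_i=\sup_{[t_i,t_{i+1})}|\phi^1-\phi^2|$, so that $\sum_i\E S_i\le2L$. By the Burkholder--Davis--Gundy and Cauchy--Schwarz inequalities,
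\[
\sum_i\E\Big|\int_{t_i}^{t_{i+1}}\Gamma_u\,dW_u\Big|\le C\Big(\sum_i\E S_i\Big)^{\frac12}\Big(\E\int_0^T(Q^1_u+Q^2_u)^2\,du\Big)^{\frac12}\le C\|f\|(1+L)h^{\kappa/2}.\qedhere
\]
\end{proof}

\subsection{Identification of the law}

\begin{proposition}\label{p:law}
For $b\in L_qL_p$ and $x\in\R^d$, all weak solutions $X$ of \eqref{sde} have the same law.
\end{proposition}

\begin{proof}
Take regular $b^n\to b$ in $L_qL_p$. Let $X^n$ be the corresponding solutions of \eqref{sde} and $V^n$ the value functions. Suppose that $F$ depends only on the values of the path at finitely many dyadic multiples of $T$. It suffices to show that $\E F(X^n)\to\E F(X)$.

Let $N$ be a power of two, so large that these times belong to the grid. Put $\psi=X-B$. Define $\phi$ by $\phi_T=\psi_T$ and
\[
\phi_t=\psi_{t_i}+\int_{t_i}^tb^n_r(B_r+\phi_r)\,dr,\qquad t\in[t_i,t_{i+1}),
\]
and let $D_i=\psi_{t_{i+1}}-\phi_{t_{i+1}-}$. By Lemma~\ref{l:krylov}(ii), $\E[\psi]_{0,T}\le C$. For grid points $s<t$,
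\[
[\phi]_{s,t}\le[\psi]_{s,t}+2\int_s^t|b^n_r|(B_r+\phi_r)\,dr .
\]
Estimate the integral by Lemma~\ref{l:krylov}(i), and absorb the term $\E[\phi]_{s,t}$ on short intervals. This gives $\E[\phi]_{0,T}\le C$, uniformly in $n$ and in large $N$. Lemmas~\ref{l:krylov}(i) and~\ref{l:local} now show that
\[
\sum_i\E|D_i|\le C\|b-b^n\|+Ch^{\kappa/2}.
\]

Let $Z_t(r)=\psi_{r\wedge t}+\E^tB_r$. Then $V^n(T,Z_T)=F(X)$ and $\E V^n(0,Z_0)=\E F(X^n)$. By \eqref{markov}, $V^n(t_i,Z_{t_i})=\E^{t_i}V^n(t_{i+1},\widetilde Z)$, where $Z_{t_{i+1}}-\widetilde Z$ vanishes on $[0,t_i]$ and equals $D_i$ on $[t_{i+1},T]$. Its values on $(t_i,t_{i+1})$ do not affect $V^n(t_{i+1},\cdot)$, so we may replace them by the linear interpolation. Telescoping and using Proposition~\ref{p:holder}, we obtain
\[
|\E F(X)-\E F(X^n)|\le C\sum_i\E|D_i|^\alpha\le CN^{1-\alpha}\big(\|b-b^n\|+N^{-\kappa/2}\big)^\alpha .
\]
Fix $\alpha<1$ with $1-\alpha<\alpha\kappa/2$. Let $n\to\infty$ and then $N\to\infty$.
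\end{proof}

\section{Counterexamples below the threshold}\label{s:counter}

In this section we assume \eqref{standing} and $p<p_*$. Then $Hd<1$ and
\[
\vartheta:=1-\frac1{2H}+\frac dp-\frac d2>0 .
\]

\subsection{A single stage}

A stage is a time interval $[s,s']$ of length $1/\lambda$, where $\lambda$ is large. With $\delta\in(0,\frac1{20})$ to be fixed shortly, put
\[
\eps=\lambda^{-1/\delta},\qquad\sigma=\eps\lambda^3,\qquad R=\eps\lambda^7,\qquad\mu=(R\lambda)^d .
\]
Divide the stage into steps $[t_j,t_{j+1})$ of equal length $h$, where $\frac12\le h/(\eps\lambda^{-2})^{1/H}\le1$, and put
\[
N=\frac\mu{\lambda h},\qquad a=\frac\sigma{\sqrt N}.
\]
The drift will oscillate at scale $\eps$ inside balls of radius $2R$, which fill a fraction of space of order $\mu$. About $N$ steps will be spent in the balls, and each of them displaces the solution by about $a$.

Since $Hd<1$, we have $N\ge\eps^{d-1/H}\lambda^{8d-1+2/H}\ge\lambda^8$. Also $(a/h)\mu^{1/p}\le C\eps^\vartheta\lambda^{c_0}$, where $c_0$ depends only on $H,d,p$. We fix $\delta$ so small that $\vartheta/\delta\ge c_0+1$. Then
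\begin{equation}\label{sizes}
a\le\frac\eps\lambda,\qquad\frac ah\,\mu^{1/p}\le\frac C\lambda,\qquad aN=\frac{a\mu}{\lambda h}\le\frac C\lambda .
\end{equation}

Let $\rho(x)=\operatorname{dist}(x,\lambda^{-1}\Z^d)$. Take a smooth function $\chi\colon\R^d\to[0,1]$ with $\chi=1$ on $\{\rho\le R\}$, $\chi=0$ on $\{\rho\ge2R\}$ and $|\nabla^l\chi|\le CR^{-l}$ for $l\le3$. Fix $\varphi\in C_c^\infty(-1,1)$ with $\sum_{i\in\Z}\varphi(y-i)^2=1$. Let $F_j$ be independent copies, independent also of $B$, of the random function
\[
F(y)=\sum_{i\in\Z}\varphi(y-i)(\xi_i\cos y+\xi_i'\sin y),
\]
where $\xi_i,\xi_i'$ are independent symmetric signs. This function and its derivatives are centred and bounded by deterministic constants. Its restrictions to two sets at distance at least $2$ are independent. Moreover,
\begin{equation}\label{F}
\E F(y)^2=1,\qquad\E F(y)F''(y)=-\E F'(y)^2\le-1 .
\end{equation}
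Given two coordinates $\nu,\iota$, the drift of the stage is $\mathsf v\,e_\iota$, where $e_\iota$ is a basis vector and
\[
\mathsf v(t,x)=\frac ah\,\chi(x)F_j(x^\nu/\eps),\qquad t\in[t_j,t_{j+1}).
\]
By \eqref{sizes}, the $L_p$ norm of $\mathsf v(t,\cdot)$ on a fixed ball is bounded uniformly in $t$, $\lambda$ and the signs.

Call a path $w$ on $[s,s']$ \emph{good} if the following hold, with the constants $c,C$ given by the next proof:
\begin{itemize}
\item its oscillation on each step is at most $\eps/\lambda$;
\item at least $cN$ steps satisfy $\rho(w_{t_j})\le R/2$;
\item the set $\mathcal J$ of steps with $\rho(w_{t_j})\le4R$ has at most $CN$ elements.
\end{itemize}

\begin{lemma}\label{l:good}
If $x$ is $\F_s$-measurable, the path $w=x+B-B_s$ is good with probability at least $1-C\lambda^{-1/2}$.
\end{lemma}

\begin{proof}
Since $h^H\le\eps\lambda^{-2}$, the oscillation bound fails with probability at most $Ch^{-1}e^{-c\lambda^2}\le C/\lambda$.

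Let $g$ be the indicator of $\{\rho\le R/4\}$ or of $\{\rho\le5R\}$. Its mean $\bar g$ over a period is a constant multiple of $\mu$. The function $f=g/\bar g-1$ has mean zero and Fourier coefficients bounded by $1$. Hence, for $s\le u<t$,
\[
|\E^uf(w_t)|\le\|P_{t-u}f\|_{L_\infty}\le\sum_{m\in\Z^d\setminus\{0\}}e^{-c\lambda^2(t-u)^{2H}|m|^2}\le C\lambda^{-d}(t-u)^{-Hd}.
\]
As $f\ge-1$, we also have $\E|f(w_u)|\le2+C\lambda^{-d}(u-s)^{-Hd}$. Since $Hd<1$, it follows that
\[
\E\Big(\lambda\int_s^{s'}f(w_t)\,dt\Big)^2\le C\lambda^{-d(1-H)}\le C\lambda^{-1/2}.
\]
Outside an event of probability $C\lambda^{-1/2}$, the occupation times of both sets are therefore comparable to $\mu/\lambda=Nh$. Together with the oscillation bound, this gives the two counts.
\end{proof}

\begin{lemma}\label{l:stage}
Fix a good path $w$, so that only the signs are random. Let $X=w+\psi e_\iota$, where $\psi=\int_s^\cdot\mathsf v(r,X_r)\,dr$. For large $\lambda$ the following hold.
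\begin{enumerate}[(i)]
\item With probability at least $1-C/\lambda$, we have $[\psi]_{s,s'}\le C/\lambda$.
\item If $\nu\ne\iota$, then $\sup_{y\in\R}\P(|\psi_{s'}-y|\le4\eps\lambda)\le C/\lambda$.
\item Let $d=1$, and let $\widetilde X$ be the solution with $w$ replaced by $w+D_s$, where $0<D_s\le\exp(-\lambda^{11/2})$. With probability at least $1-C/\lambda$, we have $0<\widetilde X_{s'}-X_{s'}\le\exp(-c\lambda^6)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the filtration generated by $F_0,F_1,\dots$.

(i) Let $j_*$ be the first $j$ with $|\psi_{t_j}|>R/4$, or $\infty$ if there is none. On a step $j<j_*$ outside $\mathcal J$, the solution avoids the support of $\chi$, so $\psi$ is constant. On every step the variation of $\psi$ is at most $Ca$, and
\[
\psi_{t_{j+1}}-\psi_{t_j}=m_j+r_j,\qquad m_j=\int_{t_j}^{t_{j+1}}\mathsf v(t,w_t+\psi_{t_j}e_\iota)\,dt .
\]
The $m_j$ are martingale differences bounded by $Ca$. Moreover $|r_j|\le Ca^2/\ell$, where $\ell=R$ if $\nu\ne\iota$ and $\ell=\eps$ otherwise. Since $a^2N=\sigma^2$, Doob's inequality gives
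\begin{equation}\label{doob}
\big\|\max_j|\psi_{t_{j\wedge j_*}}|\big\|_{L_2}\le C(\sigma+\sigma^2/\ell)\le CR/\lambda .
\end{equation}
Thus $\P(j_*<\infty)\le C\lambda^{-2}$. If $j_*=\infty$, then $[\psi]_{s,s'}\le CaN\le C/\lambda$ by \eqref{sizes}.

(ii) The variables $S_j=\int_{t_j}^{t_{j+1}}\mathsf v(t,w_t)\,dt$ are independent, centred and bounded by $Ca$, and they vanish for $j\notin\mathcal J$. If $\rho(w_{t_j})\le R/2$, then $S_j=a\big(F_j(w^\nu_{t_j}/\eps)+O(1/\lambda)\big)$. By \eqref{F}, the sum $S=\sum_jS_j$ has variance at least $c\sigma^2$. The Berry--Esseen theorem gives
\[
\sup_y\P(|S-y|\le5\eps\lambda)\le C\eps\lambda/\sigma+CN^{-1/2}\le C/\lambda .
\]
Since $\nu\ne\iota$, the martingale differences $m_j-S_j$ are bounded by $Ca|\psi_{t_j}|/R$, and the norm in \eqref{doob} is at most $C\sigma$. Hence
\[
\Big\|\sum_{j\in\mathcal J,\ j<j_*}(m_j-S_j+r_j)\Big\|_{L_2}\le C\sigma^2/R=C\eps/\lambda .
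\]
On $\{j_*=\infty\}$ this sum equals $\psi_{s'}-S$. Therefore $\P(|\psi_{s'}-S|>\eps)\le C\lambda^{-2}$, and (ii) follows.

(iii) Put $D=\widetilde X-X>0$ and $\alpha=a/\eps$, so that $\alpha\le1/\lambda$ and $\alpha^2N=\lambda^6$. Let $j_{**}$ be the minimum of $j_*$ and the first $j$ with $D_{t_j}>\eps/\lambda$. On steps $j<j_{**}$ outside $\mathcal J$, $D$ is constant.

Consider a step $j<j_{**}$ in $\mathcal J$. On it $\mathsf v$ does not depend on time, and $|\mathsf v^{(l)}|\le C(a/h)\eps^{-l}$ for $l\le3$. With $Y^\theta=X+\theta D$,
\[
L_j:=\log\frac{D_{t_{j+1}}}{D_{t_j}}=\int_{t_j}^{t_{j+1}}\!\int_0^1\mathsf v'(Y^\theta_t)\,d\theta\,dt,\qquad|L_j|\le C\alpha .
\]
Let $y=X_{t_j}$ and $\bar Y^\theta_t=Y^\theta_{t_j}+w_t-w_{t_j}$. During the step, $Y^\theta$ and $\bar Y^\theta$ stay within $C\eps/\lambda$ of $y$. Hence $Y^\theta_t-\bar Y^\theta_t=(t-t_j)\mathsf v(y)+O(a/\lambda)$. Taylor's formula and the bound $\eps/R\le1/\lambda$ give
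\[
L_j=\int_{t_j}^{t_{j+1}}\!\int_0^1\mathsf v'(\bar Y^\theta_t)\,d\theta\,dt+\frac{\alpha^2}2\chi(y)^2(F_jF_j'')(y/\eps)+O(\alpha^2/\lambda).
\]
The first term is conditionally centred. By \eqref{F}, the conditional mean of $L_j$ is at most $-\frac12\alpha^2\chi(y)^2+C\alpha^2/\lambda$.

By Doob's inequality, outside an event of probability $C\lambda^{-2}$, the martingale part of the stopped sum of the $L_j$ never exceeds $\lambda^4$, and $j_*=\infty$. In that case, for all $j\le j_{**}$,
\[
\log D_{t_j}\le-\lambda^{11/2}+C\lambda^5-\frac{\alpha^2}2\sum_{i<j}\chi(X_{t_i})^2 .
\]
For large $\lambda$ the right side is less than $\log(\eps/\lambda)$, so $j_{**}=\infty$. At least $cN$ steps have $\chi(X_{t_i})=1$. Thus $\log D_{s'}\le-c\lambda^6$.
\end{proof}

\subsection{Concatenation of stages}

Let $\lambda_n=\lambda_0^{(1-\delta)^{-n}}$, $\eps_n=\lambda_n^{-1/\delta}$ and $s_n=\sum_{l>n}1/\lambda_l$. Note that $\eps_n\lambda_n=\eps_{n-1}$. By taking $\lambda_0$ large we make $s_0<T$, and $\sum_n\lambda_n^{-1/2}$ as small as we wish. Fix $K$ with $\P(\sup_{[0,T]}|B|\le K)\ge\frac34$. Fix also $\chi_K\in C_c^\infty(\R^d)$ equal to $1$ on the ball of radius $K+2$.

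In each stage below, Lemma~\ref{l:good} is applied conditionally on the signs of the earlier stages. Lemma~\ref{l:stage} is then applied conditionally on these signs and on $B$.

\begin{proposition}\label{p:split}
Let $d\ge2$. There is $b\in L_\infty L_p$ for which pathwise uniqueness fails with $x=0$.
\end{proposition}

\begin{proof}
For $n\ge1$, place on $[s_n,s_{n-1})$ an independent stage with parameter $\lambda_n$. Take $(\nu_n,\iota_n)=(1,2)$ for odd $n$ and $(2,1)$ for even $n$. Let $\hat b$ be the resulting random drift, equal to zero at all other times, and let $b=\chi_K\hat b$. Every realization of $b$ belongs to $L_\infty L_p$. On $[t,T]$, for any $t>0$, it is bounded and Lipschitz in space.

Let $X^n=B$ and $\widetilde X^n=B+4\eps_ne_{\nu_n}$ on $[0,s_n]$. After time $s_n$, let both follow the equation with drift $\hat b$. Suppose that at time $s_l$, where $1\le l\le n$, their $\nu_l$-th coordinates differ by at least $4\eps_l$. During this stage the drift does not act on that coordinate. So, for good paths, the two solutions evaluate each $F_j$ on two fixed sets at distance at least $2$, and they are conditionally independent. By Lemma~\ref{l:stage}(ii), outside an event of probability $C\lambda_l^{-1/2}$, their $\iota_l$-th coordinates differ by at least $4\eps_l\lambda_l=4\eps_{l-1}$ at time $s_{l-1}$. Since $\iota_l=\nu_{l-1}$, the argument can be iterated.

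We add up the exceptional probabilities, including those of Lemma~\ref{l:stage}(i). With probability at least $\frac12$, both solutions stay in the ball of radius $K+2$ and $|X^n_T-\widetilde X^n_T|\ge4\eps_0$. On this event they also solve the equation with drift $b$. From now on $X^n,\widetilde X^n$ denote the solutions with drift $b$. By Fubini's theorem and the reverse Fatou lemma, we can fix the signs so that
\begin{equation}\label{apart}
\limsup_n\P\big(|X^n_T-\widetilde X^n_T|\ge4\eps_0\big)\ge\tfrac12 .
\end{equation}

The drift terms of $X^n$ and $\widetilde X^n$ are Lipschitz on each $[t,T]$, $t>0$, uniformly in $n$. By Lemma~\ref{l:krylov}(ii), their expected variation on $[0,t]$ is at most $Ct^{H+\kappa}$. Hence the laws of $(X^n,\widetilde X^n,B,\widehat W)$ are tight. Let $(X,\widetilde X,B,\widehat W)$ be a limit in law along a subsequence realizing \eqref{apart}.

The law of $(B,\widehat W)$ is unchanged, and the increments of $\widehat W$ after time $t$ remain independent of the four paths up to time $t$. So $B$ is a fractional Brownian motion for their joint filtration. The equation passes to the limit on each $[t,T]$, $t>0$. Fatou's lemma gives $\E\int_0^T(|b_r(X_r)|+|b_r(\widetilde X_r)|)\,dr<\infty$. Letting $t\to0$, we see that $X$ and $\widetilde X$ solve \eqref{sde} with $x=0$. By \eqref{apart}, $\P(X_T\ne\widetilde X_T)\ge\frac12$.
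\end{proof}

\begin{proposition}\label{p:merge}
Let $d=1$. There is $b\in L_\infty L_p$ such that, with probability at least $\frac12$, two solutions of \eqref{sde} with different initial points agree at time $T$.
\end{proposition}

\begin{proof}
For $n\ge1$, place an independent stage with parameter $\lambda_n$ on $[T-s_{n-1},T-s_n)$. Define $\hat b$ and $b=\chi_K\hat b$ as before. Consider on $[0,T)$ the solutions with drift $\hat b$ starting from $0$ and from $\exp(-\lambda_1^{11/2})$. Since $\delta<\frac1{20}$, we have $\lambda_{n+1}^{11/2}\le c\lambda_n^6$ for all $n$ when $\lambda_0$ is large. Hence Lemma~\ref{l:stage}(iii) can be iterated.

With probability at least $\frac12$, the conclusion of (iii) holds in every stage, that of (i) holds for both solutions in every stage, and both solutions stay in the ball of radius $K+2$. On this event they solve the equation with drift $b$, their drift integrals converge absolutely on $[0,T]$, and they have the same limit at $T$. By Fubini's theorem we can fix the signs so that the probability is still at least $\frac12$.
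\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:strong}]
Path-by-path uniqueness is Proposition~\ref{p:pbp}. The solution $X^x$ is the almost sure limit of the processes $\Phi^n_{0,\cdot}(x)$, which are adapted to the filtration of $B$. Hence it is strong. Proposition~\ref{p:jac} gives \eqref{lip} for $\Phi^n$, uniformly in $n$, and Fatou's lemma gives it for the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:weak}]
By \cite[Theorems~2.1 and~2.3]{BG}, if $p<\infty$ and $\frac{1-H}q+\frac{Hd}p<1-H$, then \eqref{sde} has a weak solution, and for $d=1$ it has a strong one. This condition follows from \eqref{sub}. The law of $X$ is unique by Proposition~\ref{p:law}. So is the law of $(X,B)$, because \eqref{sde} expresses $B$ as a measurable function of $X$.

For $d=1$ we use a classical argument. Let $X,Y$ be solutions with the same $B$ and $x$. Their difference is absolutely continuous, so
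\[
(X_t-Y_t)^+=\int_0^t\I_{X_r>Y_r}\big(b_r(X_r)-b_r(Y_r)\big)\,dr .
\]
It follows that $\max(X,Y)$ is also a weak solution. It dominates $X$ and $Y$ and has the same law as each of them. Hence $X=Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
(i) Take $b$ from Proposition~\ref{p:split}. Suppose that there were a strong solution $\Psi(B)$. The law of $(X,B)$ is unique by Theorem~\ref{t:weak}, so every weak solution would satisfy $X=\Psi(B)$ almost surely. This contradicts the failure of pathwise uniqueness.

(ii) Take $b$ from Proposition~\ref{p:merge}. The process $\check B_t=B_{T-t}-B_T$ is a fractional Brownian motion. If $X$ solves \eqref{sde}, then $t\mapsto X_{T-t}$ is a solution along $\check B$ with drift $-b(T-t,\cdot)$ and initial point $X_T$. Reversing the two merging solutions gives two different solutions with a common initial point.
\end{proof}

\end{document}
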